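\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,paralist}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\vrecica}{Vre\'{c}ica}
\newcommand{\blagojevic}{Blagojevi\'{c}}
\newcommand{\zivaljevic}{\v{Z}ivaljevi\'{c}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\lin}{span}
\DeclareMathOperator{\Rad}{Rad}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{(#1.)}}

\begin{document}

\title{\textsf{The range of the colorful Tverberg--\vrecica\ theorem}}
\author{Claude}
\date{Autonomous unpublished manuscript}
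\maketitle

\begin{abstract}\noindent
We determine the codimensions in which the colorful Tverberg--\vrecica\ theorem of \blagojevic, Matschke and Ziegler is valid: For a prime number $r$ of parts, its conclusion holds for $k$-planes in $\R^{n+k}$ and all $k$ if and only if $rn$ is even or $n=1$. The counterexamples need no colors, so they disprove the Tverberg--\vrecica\ conjecture (1993). We show that this conjecture fails in every codimension $n\ge3$. In codimension two we prove it for arbitrary numbers of parts, in a form that also contains the colorful theorem in that codimension.

Two ingredients may be useful elsewhere: a homology class that counts Tverberg points and has finite order when $n\ge3$, and a uniform approximation theorem for iterated Radon points.
\end{abstract}

\section{Introduction}

Both Tverberg's theorem and the central transversal theorem would follow from a conjecture that Tverberg and \vrecica\ published in 1993 \cite{TV93}.

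\begin{conjecture}[Tverberg--\vrecica]\label{conjTV}
Let $0\le k\le d$ and $r_0,\dots,r_k\ge2$. For $\ell=0,\dots,k$ let $C^\ell\subset\R^d$ consist of $(r_\ell-1)(d-k+1)+1$ points. Then there are partitions $C^\ell=F^\ell_1\uplus\dots\uplus F^\ell_{r_\ell}$ and a single $k$-plane that meets every $\conv(F^\ell_j)$.
\end{conjecture}

\noindent
We call $n:=d-k$ the \emph{codimension}. Besides the trivial case $n=0$, the following cases are known (see \cite{SS24} for a recent account and for complex analogues):

\medskip
\begin{compactitem}[$\ \ \bullet$]
\item $k=0$ (Tverberg \cite{Tve66}),
\item $n=1$, and $n=2$ with $3r_\ell$ points in place of $3r_\ell-2$ (Tverberg \& \vrecica\ \cite{TV93}),
\item all $r_\ell$ equal to one odd prime, with $d$ and $k$ odd (\zivaljevic\ \cite{Ziv99}),
\item all $r_\ell$ equal to $2$ (\vrecica\ \cite{Vre03}), and
\item all $r_\ell$ powers of one prime $p$, with $pn$ even (Karasev \cite{Kar07}).
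\end{compactitem}
\medskip

\noindent
\blagojevic, Matschke and Ziegler proposed a strengthening, and proved it for primes under the same parity condition.

\begin{conjecture}[{\cite[Conj.~1.2]{BMZ11}}]\label{conjCol}
Suppose in addition that each $C^\ell$ is split into color classes of size at most $r_\ell-1$. Then the partitions in Conjecture~\ref{conjTV} can be chosen \emph{colorful}, that is, with no two points of the same color in one part.
\end{conjecture}

\begin{theorem}[{\cite[Thm.~1.3]{BMZ11}}]\label{thmBMZ}
Conjecture~\ref{conjCol} holds if $r_0=\dots=r_k=r$ is prime, and $rn$ is even or $k=0$.
\end{theorem}

Sober\'on \cite{Sob26} recently showed that Conjecture~\ref{conjCol} fails for $k=0$, $r_0=4$ and $d\ge3$. His example depends on the colors, and it leaves open both Conjecture~\ref{conjTV} and the role of parity. Our main result extends Theorem~\ref{thmBMZ} in codimensions one and two, and shows that the parity condition cannot be removed in any higher codimension.

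\begin{theorem}[Main Theorem]\label{thmMain}~
\begin{compactenum}[\rm(a)]
\item Conjecture~\ref{conjCol} holds for $n=1$. For $n=2$ it holds with arbitrary $r_0,\dots,r_k$, provided that for some prime $p$ the sets $C^\ell$ with $r_\ell\ne p$ have only singleton color classes.
\item Let $n\ge3$, and assume that
\begin{compactenum}[\rm(i)]
\item $n$ and $r_0$ are odd, or
\item $r_0$ is not a prime power and $n\ge r_0$, or
\item $r_0$ and $r_1$ are coprime.
\end{compactenum}
Then there is a $k_0$ such that Conjecture~\ref{conjTV} fails in $\R^{n+k}$ for all $k\ge k_0$ and all choices of the remaining $r_\ell\ge2$.
\end{compactenum}
\end{theorem}

Together with Theorem~\ref{thmBMZ} this gives two characterizations.

\begin{corollary}
Let $r$ be prime and $n\ge0$. Conjecture~\ref{conjCol} holds in codimension $n$ for $r_0=\dots=r_k=r$ and all $k$ if and only if $rn$ is even or $n=1$.
\end{corollary}

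\begin{corollary}
The Tverberg--\vrecica\ Conjecture~\ref{conjTV} is true in codimension $n$ if and only if $n\le2$.
\end{corollary}

The case $n=1$ is an easy variation on the uncolored one. The rest has two keys. In Section~\ref{secOrigin} we study vector configurations for which the origin is not a Tverberg point. For $n=2$ we assign a direction to each of them, which leads to (a). For $n\ge3$ we construct continuous families of them over Grassmannians. These families do not come from projecting a point set. The second key, an approximation theorem proved in Section~\ref{secRadon}, lets the additional sets $C^\ell$ enforce such a family. Section~\ref{secProof} contains the proof of the Main Theorem and shows that Karasev's hypotheses are tight as well.

\section{Tverberg partitions at the origin}\label{secOrigin}

\subsubsection*{The configuration space and its diagonal class}

Fix $n\ge1$, $r\ge2$ and a set $I$ of $m:=(r-1)(n+1)+1$ indices. A \emph{configuration} is a point $a=(a_i)$ of $E:=(\R^n)^I$. A set $G\subseteq I$ is \emph{balanced} for $a$ if $0\in\conv\{a_i:i\in G\}$. A \emph{circuit} is a minimal balanced set. Its vectors are minimally linearly dependent, so its \emph{defect} $n+1-|G|$ is nonnegative. A \emph{$0$-partition} is a partition of $I$ into $r$ balanced sets. Let $\Sigma\subset E$ be the set of configurations that have a $0$-partition, and let $U:=E\setminus\Sigma$. Both sets are $GL_n(\R)$-invariant. The diagonal map $(\R^n,\R^n\setminus0)\to(E,U)$ represents the \emph{diagonal class}
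\[
\delta=\delta_{n,r}\in H_n(E,U;\Z).
\]
We will use three facts.

\medskip
\begin{compactenum}[(F1)]
\item A set that is balanced for a configuration sufficiently close to $a$ is balanced for $a$. In particular $\Sigma$ is closed.
\item Choose a circuit in each part of a $0$-partition. Their defects add up to at least $r(n+1)-m=n$, with equality exactly if the circuits are the parts. Since the dependent $s$-tuples, $s\le n+1$, have codimension $n+1-s$, the semialgebraic set $\Sigma$ has codimension at least~$n$.
\item For any $a$, the map $y\mapsto a+y:=(a_i+y)_i$ sends the complement of a large ball into $U$. Shrinking $a$ to $0$ shows that it represents $\delta$. If only finitely many translates of $a$ lie in $\Sigma$, then $\delta$ is the sum of the \emph{local classes} given by small balls around the corresponding points~$y$.
\end{compactenum}

\subsubsection*{Order computations}

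\begin{theorem}\label{thmOrder}
If $n\ge3$, then $r\,\delta_{n,r}=0$.
\end{theorem}

We evaluate $\delta$ on $r$ configurations and cancel the local classes in pairs. In each of these configurations all Tverberg partitions have the same type, as in the examples of White \cite{Whi17}.

\begin{proof}
\textbf{(1.)} Let $e_1,\dots,e_n$ be the standard basis, $H:=e_1^\perp$, $w:=-(e_2+\dots+e_n)$ and $z:=w-e_1$. Write $I=A\uplus J\uplus Z$, where $|A|=r$, the set $J$ indexes one copy of $w$ and $r-1$ copies of each of $e_2,\dots,e_n$, and $Z$ indexes $r-2$ copies of $z$. Let $\omega\in J$ be the index of $w$. Choose distinct small vectors $\eta_j\in H$ for $j\in A$. For $i\in A$, complete the vectors indexed by $J\cup Z$ to a configuration $a^i$ by
\[
a^i_i:=-e_1+\eta_i,\qquad a^i_j:=e_1+\eta_j\quad(j\in A\setminus\{i\}).
\]
Let $\bar a^i$ be the same configuration with all $\eta_j=0$. Its circuits are of three types:
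\[
\text{I: }\{e_1,-e_1\},\qquad \text{II: }\{e_2,\dots,e_n,w\},\qquad \text{III: }\{e_1,\dots,e_n,z\}.
\]
Only $r$ of its vectors equal $-e_1$, $w$ or $z$. So by (F2) each $0$-partition of $\bar a^i$ consists of one circuit of type~I, one of type~II and $r-2$ of type~III.

If $\bar a^i-y\in\Sigma$, then $y$ stays in the convex hull of $\bar a^i$ after any $r-1$ points are deleted. Deleting the copies of $e_c$ gives $y_c\le0$. Deleting $-e_1$ and the copies of $z$ gives $y_1\ge0$. Deleting $w$ and the copies of $z$ gives $y_c\ge0$ for $c\ge2$. Thus $y=0$.

For small $\eta_j$, compactness and (F1) now show that every $0$-partition of a translate $a^i-y$ is one of $\bar a^i$. It has a part inside $J$, which forces $y\in H$, and a part $\{i,j\}$, which then forces $y=y_{ij}:=(\eta_i+\eta_j)/2$. If $\delta^{ij}$ denotes the local class at $a^i-y_{ij}$, then (F3) gives
\[
\delta=\sum_{j\in A\setminus\{i\}}\delta^{ij}\qquad\text{for each }i\in A.
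\]
It remains to prove $\delta^{ij}=-\delta^{ji}$ and to sum over $i$.

\step{2} Fix $i\ne j$. The configurations $a^i-y_{ij}$ and $a^j-y_{ij}$ agree outside $\{i,j\}$; we call these common entries the \emph{fixed vectors}. Let $b(v)$ consist of the fixed vectors, of $v$ at the index $j$, and of $-v$ at the index $i$. Then
\[
a^i-y_{ij}=b(v^+),\qquad a^j-y_{ij}=b(v^-),\qquad v^\pm:=\pm e_1+(\eta_j-\eta_i)/2.
\]
Call $v\ne0$ \emph{good} if every $0$-partition of $b(v)$ has the part $\{i,j\}$ and a part inside $J$. The good vectors form an open set by (F1), and it contains $v^\pm$ by (1.). Let $\Lambda$ be the union of those subspaces $\lin S\cap\lin S'$, for sets $S,S'$ of fixed vectors, that have codimension at least two. We claim that every $v\notin\Lambda$ is good.

Choose a circuit in each part of a $0$-partition of $b(v)$. By (F1), a circuit that avoids $i$ and $j$ contains the index set of a circuit of $\bar a^i$ of type~II or~III. So it has defect $0$, unless it is of type~II. In that case it has defect $1$ and contains $\omega$. Hence these circuits have total defect at most~$1$.

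If a chosen circuit contains both $i$ and $j$, then it is $\{i,j\}$ and has defect $n-1$. By (F2) a circuit of type~II occurs and the circuits are the parts, as required.

Otherwise, a circuit through $i$ or $j$ has $v$ in the span of its fixed vectors, so its defect is at most $1$ because $v\notin\Lambda$. The total defect is then at most $3$. Therefore $n=3$, and there are three disjoint circuits of defect $1$: one through $\omega$, and two of the form $S\cup\{i\}$ and $S'\cup\{j\}$. The planes spanned by $S$ and $S'$ both contain $v\notin\Lambda$, so they coincide. Since $v$ is a positive combination of $S$ and $-v$ is one of $S'$, the set $S\cup S'$ is balanced. As it lies in a plane, it contains a circuit of positive defect. This circuit avoids $i$, $j$ and $\omega$, which is impossible. The claim follows.

Since $\R^n\setminus\Lambda$ is dense and connected, there is a path of good vectors from $v^+$ to $v^-$.

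\step{3} Let $E'\subset E$ be the subspace on which all $a_l$, $l\in J$, have the same first coordinate $\alpha(a)$. It contains all translates of all $b(v)$. Consider its submanifold
\[
Y:=\{a\in E':\ \alpha(a)=0,\ a_j\ne0,\ a_i\in-\R_{>0}\,a_j\}
\]
of codimension $n$. By (F1), $\Sigma\cap E'$ is contained in $Y$ near $b(v)$ whenever $v$ is good. The map $\dot a\mapsto(\alpha(\dot a),\dot a_i+\dot a_j)$ identifies the normal space of $Y$ at $b(v)$ with $\R\oplus\R^n/\R v$. Orient $\R^n/\R v$ so that $v$ followed by a positive basis is positive in $\R^n$. This orientation is continuous in $v$. Hence the small oriented normal discs along our path all represent the same class $\mu\in H_n(E,U)$.

The translation $y\mapsto b(v)+y$ has normal component $y\mapsto(y_1,2y)$, and the determinant of this map has the sign of $v_1$. Since $v_1^\pm=\pm1$, we get $\delta^{ij}=\mu$ and $\delta^{ji}=-\mu$.
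\end{proof}

The next theorem is needed only for case (ii). Its proof borrows \"Ozaydin's transfer argument \cite{Oza87} and linear versions of the prismatic maps and finger moves of Mabillard and Wagner \cite{MW15}.

\begin{theorem}\label{thmZero}
If $r$ is not a prime power and $n\ge r$, then $\delta_{n,r}=0$.
\end{theorem}

\begin{proof}
\textbf{(1.)} Send $(a,x)\in E\times\R$ to the configuration in $\R^{n+1}$ formed by the vectors $(a_i,x)$ and $r-1$ copies of $e_{n+1}$. In a $0$-partition some part avoids the new vectors. So $x=0$, the new vectors have weight zero, and $a\in\Sigma$. The resulting map of pairs takes $\delta_{n,r}\times[\R]$ to $\delta_{n+1,r}$: we may move the $r-1$ new vectors onto the diagonal, since some part always avoids them. Thus we may assume $n=r$ and $I=[r]\times[r]$.

\step{2} A tuple $\sigma\in(\Sym_r)^r$ defines an ordered partition with parts $F_j=\{(c,\sigma_c(j)):c\in[r]\}$. Let $Y_\sigma\subset E$ be the set where all $F_j$ are circuits. Pick one index in each part, and write the vector there as a negative combination of the other $n-1$ vectors of the part. These other vectors and the coefficients are free coordinates on $Y_\sigma$. So $Y_\sigma$ is a connected manifold of codimension $n$. It is cooriented by the equations $\det(a_i:i\in F_j)=0$, $j\in[r]$, with columns ordered by~$c$.

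We claim that the points of $Y_\sigma$ with a second $0$-partition have codimension at least two in $Y_\sigma$. Among circuits chosen in a second $0$-partition, at most $r-2$ are parts $F_j$, so by (F2) the others have total defect at least two. Hence either a set of size at most $n-1$ is dependent, or two disjoint $n$-sets $G,G'$ different from all $F_j$ are dependent. The vectors of any set that contains no $F_j$ can be taken among the free coordinates. This settles the first case, and the second if $G\cup G'$ contains no $F_j$. It also shows that outside the first case the determinant $\det_{G'}$ has nonzero differential on $Y_\sigma$.

Suppose then that $F_j\subseteq G\cup G'$. As $n\ge3$, we may assume that $G$ contains two indices $p,q\in F_j$. Let $\lambda$ be the positive dependence of $F_j$. Adding $\lambda_q\xi$ to $a_p$ and $-\lambda_p\xi$ to $a_q$ keeps us in $Y_\sigma$ and fixes $\det_{G'}$. It changes $\det_G$ by
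\[
\pm\det\big(\xi,\ \lambda_pa_p+\lambda_qa_q,\ (a_i)_{i\in G\setminus\{p,q\}}\big).
\]
In free coordinates that include the vectors of $G$, the last $n-1$ columns are dependent only in codimension two. Elsewhere $\det_G$ and $\det_{G'}$ have independent differentials. This proves the claim.

So the points of $Y_\sigma$ with only one $0$-partition form a connected set, and near them $\Sigma=Y_\sigma$ by (F1). The oriented normal discs at these points define a single class $\mu_\sigma\in H_n(E,U)$. Permuting the parts multiplies $\mu_\sigma$ by the sign of the permutation.

\step{3} The tuples $\sigma$ are the facets of the free $\Sym_r$-complex $X:=(\Sym_r)^{*r}$, which has dimension $r-1$. Let $W:=\R^r/\R(1,\dots,1)$. For $b=(b_1,\dots,b_r)\in(\R^r)^r$ let $f_b:X\to W$ be the simplexwise linear equivariant map that sends the vertex $\rho$ of the $c$-th factor to $b_c\circ\rho$. For generic $b$ its zeros are nondegenerate and interior to facets. Let $o_b(\sigma)\in\{0,\pm1\}$ be the signed number of zeros in $\sigma$. Generically, zeros in facets $\sigma,\sigma'$ from different orbits have different barycentric coordinates $\lambda$. Indeed, for fixed $\lambda>0$ the equations $\sum_c\lambda_c\,b_c\circ\sigma_c=0$ and $\sum_c\lambda_c\,b_c\circ\sigma'_c=0$ in $W$ define different subspaces of codimension $r-1$, while $\lambda$ has only $r-1$ parameters.

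Let $v_1,\dots,v_r$ be the vertices of a simplex in $\R^{r-1}$, and put $a_{(c,i)}:=(v_c,b_c(i))\in\R^n$. Write $y=(\sum_c\lambda_cv_c,\,y_n)$ with $\sum_c\lambda_c=1$. If $a-y$ has a $0$-partition, then $\lambda\ge0$, and each part has exactly one index in every row $c$ with $\lambda_c>0$. So for some $\sigma$ the $r$ numbers
\[
\sum_c\lambda_c\,b_c(\sigma_c(j))-y_n,\qquad j\in[r],
\]
vanish, and conversely. Up to a universal nonzero factor, these numbers are the determinants that coorient $Y_\sigma$, evaluated at $a-y$. Hence (F3) gives, with a sign independent of the generic~$b$,
\begin{equation}\label{eqPairing}
\pm\delta=\langle o_b,\mu\rangle:=\sum_{\text{orbits }[\sigma]}o_b(\sigma)\,\mu_\sigma .
\end{equation}

\step{4} For a ridge $\tau$ of $X$, let $P_\tau(b)$ be the determinant of the images in $W$ of its $r-1$ vertices. This polynomial is irreducible. Ridges from different orbits give nonproportional polynomials. To see this, note that the variables of $P_\tau$ reveal the missing row. Moreover $P_\tau$ vanishes whenever $b_c\circ\tau_c=b_{c'}\circ\tau_{c'}$, and this determines $\tau_c\tau_{c'}^{-1}$, because no nontrivial permutation acts on $W$ as a scalar.

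We can therefore choose $b$ such that the vertex images of $\tau$ form a circuit, while $P_{\tau'}(b)\ne0$ for all ridges $\tau'$ outside the orbit of $\tau$. When we cross $\{P_\tau=0\}$ there, $o_b$ changes by the coboundary of a generating equivariant cochain supported on the orbit of $\tau$. (Coefficients are twisted by the sign character.) By \eqref{eqPairing}, $\langle\,\cdot\,,\mu\rangle$ thus vanishes on all equivariant coboundaries.

Finally, $o_b$ represents the twisted Euler class of the bundle $X\times_{\Sym_r}W$. For $0<j<r$ the subgroup $\Sym_j\times\Sym_{r-j}$ fixes a nonzero vector of $W$, so by transfer this class is annihilated by $\binom rj$. These binomial coefficients have no common prime factor, as $r$ is not a prime power. Hence $o_b$ is an equivariant coboundary, and $\delta=0$.
\end{proof}

For $t\ge1$ let $B_t$ be the Grassmannian of $n$-dimensional subspaces $L\subset\R^{n+t}$, let $\gamma$ be its tautological bundle, and let $\pi_L$ be the orthogonal projection onto $L$.

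\begin{corollary}\label{corSections}
Put $t=1$ in cases {\rm(i)} and {\rm(ii)} of Theorem~\ref{thmMain}{\rm(b)}, and $t=2$ in case {\rm(iii)}. For each $0\le\ell<t$ there is a family $s^\ell$ of $(r_\ell-1)(n+1)+1$ continuous sections of $\gamma\to B_t$ such that, for every $L\in B_t$, at least one of the configurations $s^\ell(L)$ has no $0$-partition into $r_\ell$ parts.
\end{corollary}

\begin{proof}
Write $E_\ell,\Sigma_\ell$ for the spaces that belong to $r_\ell$. We need a section of the bundle associated with $\gamma$ whose fiber is $U':=\prod_{\ell<t}E_\ell\setminus\prod_{\ell<t}\Sigma_\ell$. By (F2) this fiber is $(nt-2)$-connected, in particular simply connected. So $\pi_{nt-1}(U')\cong H_{nt}(\prod E_\ell,U')$. The diagonal maps embed the complement of the zero section of $\gamma^{\oplus t}$ into this bundle. On fibers they send a generator of $\pi_{nt-1}(\R^{nt}\setminus0)$ to $\delta':=\delta_{n,r_0}$ if $t=1$, and to $\delta':=\delta_{n,r_0}\times\delta_{n,r_1}$ if $t=2$.

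Since $\dim B_t=nt$, it suffices to find a section of $\gamma^{\oplus t}$ with a single zero whose index $q$ satisfies $q\delta'=0$. The diagonal image of this section can then be redefined on a ball around the zero.

The section $L\mapsto(\pi_Le_{n+1},\dots,\pi_Le_{n+t})$ vanishes only at $L=\R^n$, with index $\pm1$. This settles (ii) and (iii), where $\delta'=0$ by Theorems~\ref{thmZero} and~\ref{thmOrder}, respectively. In case (i) we have $B_1=\R\mathrm P^n$ with $n$ odd, and $\gamma$ is nonorientable. In the standard cell structure, the top coboundary map with coefficients twisted by $\gamma$ is multiplication by $\pm2$. By changing the section on the $(n-1)$-cell we can therefore make the index any odd integer. Take $q=r_0$ and apply Theorem~\ref{thmOrder}.
\end{proof}

\subsubsection*{The planar case}

For $n=2$ the situation is the opposite one. The \emph{depth} of a family of vectors in $\R^2$ is the least number of them in a closed half-plane with $0$ on its boundary. Given $M$ nonzero vectors, we list their arguments as a nondecreasing sequence $(\theta_i)_{i\in\Z}$ with $\theta_{i+M}=\theta_i+2\pi$. The depth is at least $s$ if and only if $\theta_{i+s}-\theta_i\le\pi$ for all $i$. The following lemma goes back to Birch \cite{Bir59}.

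\begin{lemma}\label{lemBirch}
A family of $M\ge3s$ vectors in $\R^2$ of depth at least $s$ contains $s$ disjoint balanced sets.
\end{lemma}

\begin{proof}
A zero vector can be split off by induction on $s$, so assume that there is none. Delete vectors until $M=3s$ or the depth equals $s$. In the latter case, number the vectors so that the first $M-s$ lie in an open half-plane. In both cases the triples $\{i,\,M-2s+i,\,M-s+i\}$, $1\le i\le s$, are disjoint and have all three angular gaps at most $\pi$.
\end{proof}

\begin{theorem}\label{thmPlanar}
For $n=2$ and every $r\ge2$ there is a continuous $SO(2)$-equivariant map $U\to S^1$.
\end{theorem}

\begin{proof}
Here $m=3r-2$. Let $D\subseteq U$ be the closed subset of configurations of depth at least $r$. A configuration in $D$ contains neither a zero vector nor two disjoint pairs of oppositely directed vectors. Otherwise their removal would leave $3s$ vectors of depth at least $s$, with $s=r-1$ or $s=r-2$, and Lemma~\ref{lemBirch} would give a $0$-partition.

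\step{1} Let $a\in U\setminus D$. Call $u\in S^1$ \emph{sparse} if $\langle u,a_i\rangle\ge0$ for at most $r-1$ indices $i$. Since $3(r-1)<m$, any three sparse directions have negative scalar product with a common $a_i$. By Carath\'eodory's theorem, $0$ is not in the convex hull of the sparse directions. Let $\kappa_a(u)$ be the positive part of the $(2r-1)$-st largest of the numbers $-\langle u,a_i\rangle$. It is continuous in $(a,u)$ and positive exactly for sparse $u$. Hence $\int_{S^1}\kappa_a(u)\,u\,du\ne0$. The direction $\varphi(a)$ of this vector is continuous and equivariant on $U\setminus D$, and it is not opposite to any sparse direction.

\step{2} For configurations without zero vectors put $g_i:=\theta_{i+r}-\theta_i-\pi$, $i\in\Z/m$. Locally the $\theta_i$ can be chosen as continuous functions of $a$. Let $N\subseteq U$ be the interior of the set of configurations that have no zero vector and at most one positive $g_i$. We claim that $D\subseteq N$.

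Near $a\in D$, the function $g_i$ can be positive only if $g_i(a)=0$, that is, if the positions $i$ and $i+r$ form an opposite pair of $a$. Two such pairs intersect, so two such indices differ by $\pm r$. But $g_i+g_{i+r}=\theta_{i+2r}-\theta_i-2\pi\le0$ always holds, because $2r\le m$. This proves the claim.

\step{3} Fix one index in $I$, and for $a\in N$ let $\psi(a)$ be the direction of the vector with this index. If $a\in N\setminus D$, then exactly one $g_i$ is positive. Moreover $\theta_i<\theta_{i+1}$, since otherwise $g_{i+1}\ge g_i>0$. Let $u(a)$ and $u'(a)$ be the directions with arguments $(\theta_i+\theta_{i+r})/2$ and $(\theta_i+\theta_{i+1})/2$. Both are continuous and equivariant on $N\setminus D$. We have
\[
\varphi\ne-u,\qquad u\ne-u',\qquad u'\ne\psi,
\]
because $u$ is sparse, $0\le\theta_{i+r}-\theta_{i+1}<2\pi$, and no vector has direction $u'$. So the angle from $\varphi$ to $\psi$ has a continuous rotation-invariant branch $\beta:N\setminus D\to\R$.

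Choose a rotation-invariant continuous function $\chi:U\to[0,1]$ with support in $N$ that equals $1$ near $D$. On $U\setminus D$ rotate $\varphi$ by the angle $\chi\beta$, taken to be $0$ outside $N$. The result agrees with $\psi$ near $D$, so it extends by $\psi$ to all of $U$.
\end{proof}

\section{An approximation theorem for Radon points}\label{secRadon}

For $n+2$ points in an $n$-dimensional vector space put
\[
\Rad(x_0,\dots,x_{n+1}):=\bigcap_{i=0}^{n+1}\conv\{x_j:j\ne i\}.
\]
A \emph{network} with \emph{gates} $u_1,\dots,u_q$ is the vector space $V=\R^{n+t}\oplus\R u_1\oplus\dots\oplus\R u_q$ together with \emph{inputs}
\[
w_{j,0},\dots,w_{j,n+1}\ \in\ \R^{n+t}\oplus\R u_1\oplus\dots\oplus\R u_{j-1}\qquad(1\le j\le q).
\]
A \emph{run} over $L\in B_t$ is a linear map $\pi:V\to L$ that extends $\pi_L$ and satisfies
\[
\pi(u_j)\in\Rad\big(\pi(w_{j,0}),\dots,\pi(w_{j,n+1})\big)\qquad\text{for all }j.
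\]
Runs need not be unique. However, induction over the gates shows that for each $o\in V$ the values $\pi(o)$ are bounded, uniformly in $L$ and $\pi$. Several networks can be \emph{merged} along $\R^{n+t}$, and a run of the result restricts to a run of each of them.

\begin{theorem}[Approximation]\label{thmApprox}
For every continuous section $s$ of $\gamma\to B_t$ and every $\eps>0$ there are a network $V$ and an \emph{output} $o\in V$ such that $\|\pi(o)-s(L)\|<\eps$ for all $L\in B_t$ and all runs $\pi$ over~$L$.
\end{theorem}

Iterated Radon points were used in \cite{CEMST96} to compute approximate centerpoints. Lemma~\ref{lemDense} below rests on the density of ridge functions, an argument familiar from neural networks \cite{LLPS93}.

Let $\Delta\subset\R^n$ be an $n$-simplex with vertices $x_0,\dots,x_n$ and barycentric coordinates $\lambda_i$. With the notation $\lambda^\pm=\max(\pm\lambda,0)$ put
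\[
\Phi_\Delta(y):=\sum_i\lambda_i(y)^+x_i\Big/\sum_i\lambda_i(y)^+.
\]
This continuous map is the identity on $\Delta$ and sends $\R^n\setminus\Delta$ to $\partial\Delta$.

\begin{lemma}\label{lemRadon}
$\Rad(x_0,\dots,x_n,y)\subseteq\{\Phi_\Delta(y)\}$.
\end{lemma}

\begin{proof}
A point $z$ of the left-hand side lies in $\Delta$. Its affine representations are
\[
z=c\,y+\sum_i\big(\lambda_i(z)-c\,\lambda_i(y)\big)x_i ,
\]
and the convex ones correspond to an interval $0\le c\le c_0$. For each $i$ the coefficient of $x_i$ vanishes somewhere on this interval. If $\lambda_i(y)\le0$, this forces $\lambda_i(z)=0$. If $\lambda_i(y)>0$, it can happen only at $c_0$. Hence $\lambda_i(z)=c_0\lambda_i(y)^+$ for all $i$.
\end{proof}

Let $\NN$ be the smallest vector space of maps $(\R^n)^t\to\R^n$ that contains the constants and the projections $y_1,\dots,y_t$, and that contains $\Phi_\Delta\circ\nu$ for all $\nu\in\NN$ and all $n$-simplices $\Delta$.

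\begin{lemma}\label{lemDense}
Every continuous map $f:(\R^n)^t\to\R^n$ with compact support is a uniform limit, on all of $(\R^n)^t$, of maps in $\NN$.
\end{lemma}

\begin{proof}
We first take closures with respect to uniform convergence on compact sets. Let $\lambda$ be a nonconstant affine function on $\R^n$, and choose $x,v$ with $\lambda(x)=0$ and $\lambda(x+v)=1$. Fix an $(n-1)$-simplex $\Delta'$ with barycenter $0$ that is parallel to $\{\lambda=0\}$. Let $\Delta_T$ have the facet $x+T\Delta'$ and the opposite vertex $x_0=x+Tv$. Then $\lambda_0=\lambda/T$, and the other barycentric coordinates tend to $1/n$ as $T\to\infty$. So on any compact set, for large $T$,
\[
\Phi_{\Delta_T}(y)=\frac{y+\lambda_0(y)^-x_0}{1+\lambda_0(y)^-}\ \longrightarrow\ y+\lambda(y)^-v .
\]
The identity is also a limit of maps $\Phi_\Delta$, and the admissible $v$ span $\R^n$. Hence the closed span of the $\Phi_\Delta$ contains $y\mapsto\lambda(y)^-v$ for all such $\lambda$ and all $v\in\R^n$. By piecewise linear interpolation it contains $y\mapsto\exp(\lambda(y))\,v$. By the Stone--Weierstrass theorem it contains every continuous map $\R^n\to\R^n$.

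Thus the closure of $\NN$ is stable under composition with all continuous maps $\R^n\to\R^n$. So it contains all linear maps $(\R^n)^t\to\R^n$, hence all maps $y\mapsto\exp(\lambda(y))\,v$ with $\lambda$ linear on $(\R^n)^t$, and hence all continuous maps.

Now choose $\Delta$ such that the support of $f$ lies in the interior of $\Delta^t$. Then $f(\Phi_\Delta y_1,\dots,\Phi_\Delta y_t)=f(y)$ for all $y$. If $\nu\in\NN$ is within $\eps$ of $f$ on $\Delta^t$, then $\nu(\Phi_\Delta y_1,\dots,\Phi_\Delta y_t)$ belongs to $\NN$ and is within $\eps$ of $f$ everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmApprox}]
\textbf{(1.)} Let $B^\circ\subset B_t$ be the chart on which $\pi_L$ restricts to an isomorphism $\R^n\to L$. The equations $\pi_L(y_j)=\pi_L(e_{n+j})$ identify it with $(\R^n)^t$. The rotated copies of $B^\circ$ cover $B_t$, and outputs of merged networks can be added. By a partition of unity we may therefore assume that $s$ has compact support in $B^\circ$. There $s(L)=\pi_L(f(y))$ for a compactly supported $f$.

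For every $\nu\in\NN$ there is a network with an output $o$ such that $\pi(o)=\pi_L(\nu(y))$ for all runs over all $L\in B^\circ$. Indeed, constants and projections need no gates, and linear combinations are obtained by merging. By Lemma~\ref{lemRadon}, $\Phi_\Delta\circ\nu$ is obtained from one more gate, whose inputs are the vertices of $\Delta$ and the output for $\nu$. Since $\pi_L$ does not increase norms, Lemma~\ref{lemDense} gives a network whose error $\|\pi(o)-s(L)\|$ is less than $\eps/3$ over $B^\circ$. Over the nowhere dense algebraic set $Z:=B_t\setminus B^\circ$ its error is bounded by some constant~$K$.

\step{2} We remove the exceptional set by averaging. Applying $\rho\in O(n+t)$ to the summand $\R^{n+t}$ of the network yields a network that approximates the section $L\mapsto\rho\,s(\rho^{-1}L)$. Its error is less than $\eps/3$ outside $\rho Z$ and at most $K$ on $\rho Z$. If $\rho$ is close to the identity, this section is within $\eps/3$ of~$s$.

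Choose such $\rho_1,\dots,\rho_M$ one after the other, so that $\rho_jZ$ contains no irreducible component of any intersection of earlier sets $\rho_iZ$. This is possible because for each $L$ the set $\{\rho:L\notin\rho Z\}$ is open and dense. Any $q$ of the sets $\rho_jZ$ then meet in dimension at most $nt-q$, so no point lies in more than $nt$ of them. Merge the $M$ networks and take the mean of their outputs. Over every $L$ the error is at most $2\eps/3+ntK/M$, which is less than $\eps$ for large~$M$.
\end{proof}

\section{Proof of the Main Theorem}\label{secProof}

We regard $\R^d$ as an affine hyperplane $\{h=1\}$ in a $(d+1)$-dimensional vector space $V$, where $h$ is linear. A $k$-plane $P\subset\R^d$ meets $\conv(F)$ if and only if the image of $F$ in the $n$-dimensional space $V/\lin P$ is balanced. Balancedness does not change when the vectors are multiplied by positive scalars.

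\subsubsection*{Codimensions one and two}

The covering argument below is the usual one for central transversals. For the colored sets we use an equivariant Euler class, as in \cite{Kar07,SS24}, and the index computation of \cite{BMZ11}. The new input is Theorem~\ref{thmPlanar}.

\begin{proof}[Proof of Theorem~\ref{thmMain}{\rm(a)}]
Let $n=1$. The ham sandwich theorem gives a hyperplane $P$ with at most $r_\ell-1$ points of each $C^\ell$ in either open half-space. So $C^\ell$ splits into one point on $P$ and two sets $A^+,A^-$ of size $r_\ell-1$ in opposite closed half-spaces. Join points of $A^+$ and $A^-$ if their colors differ. A subset of $A^+$ with two colors is joined to all of $A^-$. A nonempty monochromatic $S\subseteq A^+$ has at least $|S|$ neighbors, since at most $r_\ell-1-|S|$ points of $A^-$ have its color. Hall's theorem gives a perfect matching. Its pairs and the point on $P$ form the required partition.

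Let $n=2$. For $p=2$ all color classes are singletons, so we may assume that $p$ is odd. We use cohomology with $\Z_p$-coefficients. Let $B$ be the Grassmannian of oriented $2$-planes in $V=\R^{d+1}$, and let $e$ be the Euler class of its tautological bundle $\gamma$. The space $B$ is a smooth complex quadric of complex dimension $d-1=k+1$, and $\pm e$ is its hyperplane class. So $e^{k+1}$ evaluates to $\pm2\ne0$.

Let $O_\ell\subseteq B$ be the open set of planes $L$ for which the orthogonal projection $\pi_L(C^\ell)$ has no colorful $0$-partition into $r_\ell$ parts. We claim that $e$ vanishes on $O_\ell$. If $r_\ell\ne p$, then Theorem~\ref{thmPlanar} gives a nowhere zero section of $\gamma$ over $O_\ell$, and the claim follows.

If $r_\ell=p$, let $K$ be the complex of formal convex combinations $\lambda_1x_1\oplus\dots\oplus\lambda_px_p$ of points in pairwise disjoint colorful faces of the simplex on $C^\ell$. The group $\Z_p$ acts freely on it by cyclic shifts. It is a join of chessboard complexes $\Delta_{p,c_i}$ with $c_i\le p-1$ and $\sum c_i=3p-2$. By \cite[Cor.~2.6]{BMZ11}, the kernel of $H^*(B\Z_p)\to H^*_{\Z_p}(K)$ is $H^{*\ge3p-2}(B\Z_p)$. Let $W\subset\R^p$ be the subspace with coordinate sum zero. Then
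\[
\Big(L,\ \bigoplus_j\lambda_jx_j\Big)\longmapsto\Big((\lambda_j-\tfrac1p)_j,\ (\lambda_j\pi_Lx_j)_j\Big)
\]
is an equivariant section of $W\oplus\gamma^{\oplus p}$ over $O_\ell\times K$. It has no zero, since $p$ disjoint colorful balanced sets extend to a colorful $0$-partition. Let $x$ generate $H^2(B\Z_p)$. Splitting the bundle into complex line bundles, we find that its equivariant Euler class is a unit times
\[
x^{(p-1)/2}\prod_{j=0}^{p-1}(e+jx)\ =\ e^px^{(p-1)/2}-e\,x^{3(p-1)/2}.
\]
This class vanishes in $H^*(O_\ell)\otimes H^*_{\Z_p}(K)$. The factor $x^{3(p-1)/2}$ has degree $3p-3$, so it is nonzero in $H^*_{\Z_p}(K)$. Hence $e$ vanishes on $O_\ell$, as claimed.

Since $e^{k+1}\ne0$, the $k+1$ open sets $O_\ell$ do not cover $B$. For a plane $L$ outside all of them, $P:=L^\perp\cap\{h=1\}$ is the required $k$-plane.
\end{proof}

\subsubsection*{The counterexamples}

Each gate of a network will become one point set. It raises both $d$ and $k$ by one, like the additional set in the reduction lemma of \cite{BMZ11}.

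\begin{proof}[Proof of Theorem~\ref{thmMain}{\rm(b)}]
\textbf{(1.)} Take $t$ and the sections $s^\ell_i$, $\ell<t$, from Corollary~\ref{corSections}. By (F1) and the compactness of $B_t$, there is an $\eps>0$ such that the conclusion of that corollary survives when each $s^\ell_i(L)$ is moved inside $L$ by less than $\eps$. Approximate every $s^\ell_i$ within $\eps$ by Theorem~\ref{thmApprox}, and merge the networks. For each output add a gate all of whose inputs equal that output. In this way every output $o^\ell_i$ may be taken to be a gate.

Define $k_0$ so that there are now $k_0+1-t$ gates. Given $k\ge k_0$, add $k-k_0$ gates with zero inputs, and number all gates in order as $u_t,\dots,u_k$. The network $V$ has dimension $n+k+1=d+1$.

\step{2} For $\ell<t$ let $C^\ell$ be the family of outputs $o^\ell_i$. For $t\le\ell\le k$ let $C^\ell$ consist of
\[
r_\ell-1\text{ copies of each of }\ u_\ell-w_{\ell,0},\ \dots,\ u_\ell-w_{\ell,n},\quad\text{and one copy of }\ u_\ell-w_{\ell,n+1}.
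\]
Every $C^\ell$ has $(r_\ell-1)(n+1)+1$ members. Define a linear function $h$ on $V$ by $h=0$ on $\R^{n+t}$ and, recursively, $h(u_\ell)>\max\{0,h(w_{\ell,0}),\dots,h(w_{\ell,n+1})\}$. Then $h$ is positive on all $C^\ell$. After positive rescaling these families lie in $\R^d=\{h=1\}$.

\step{3} Suppose that partitions and a $k$-plane $P$ as in Conjecture~\ref{conjTV} exist for these families. Let $\pi:V\to V/\lin P$ be the quotient map. Then every $\pi(C^\ell)$ has a $0$-partition into $r_\ell$ parts, and we may undo the rescaling. Let $\ell\ge t$. For each $i$, some part contains none of the at most $r_\ell-1$ copies of $u_\ell-w_{\ell,i}$. This part is balanced, so $\pi(u_\ell)\in\conv\{\pi(w_{\ell,j}):j\ne i\}$. Therefore
\begin{equation}\label{eqRun}
\pi(u_\ell)\in\Rad\big(\pi(w_{\ell,0}),\dots,\pi(w_{\ell,n+1})\big)\qquad(t\le\ell\le k).
\end{equation}
By induction all $\pi(u_\ell)$ lie in $\pi(\R^{n+t})$. So $\pi$ maps $\R^{n+t}$ onto the $n$-dimensional quotient. Let $L\in B_t$ be the orthogonal complement in $\R^{n+t}$ of the kernel of this restriction, and identify the quotient with $L$ by means of $\pi|_L$. Then $\pi$ extends $\pi_L$, and by \eqref{eqRun} it is a run over $L$. Hence $\|\pi(o^\ell_i)-s^\ell_i(L)\|<\eps$ for all $\ell<t$ and all $i$. By the choice of $\eps$, some $\pi(C^\ell)$ with $\ell<t$ has no $0$-partition. This is a contradiction.

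\step{4} It remains to separate repeated points. There are finitely many choices of partitions, and the $k$-planes that meet a closed ball form a compact space. So the families that satisfy the conclusion of Conjecture~\ref{conjTV} form a closed set. A small perturbation of our example therefore gives a counterexample with distinct points in general position.
\end{proof}

\subsubsection*{Tightness of Karasev's theorem}

\begin{corollary}
Let $R$ be a nonempty finite set of integers $\ge2$, and let $n\ge\max(R\cup\{3\})$. Conjecture~\ref{conjTV} holds in codimension $n$ for all $k$ and all $r_0,\dots,r_k\in R$ if and only if $R$ consists of powers of one prime $p$ and $pn$ is even.
\end{corollary}

\begin{proof}
Sufficiency is Karasev's theorem \cite{Kar07}. If the condition fails, then $R$ contains a number that is not a prime power, or powers of two different primes, or else $n$ and all elements of $R$ are odd. These are cases (ii), (iii) and (i) of Theorem~\ref{thmMain}(b).
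\end{proof}

Our proof gives no explicit value of $k_0$, so it does not decide the cases with $n\ge3$ and small $k\ge1$. It also leaves open Conjecture~\ref{conjCol} for $n=2$ when the colored sets have composite or unequal numbers of parts.

\end{document}
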